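\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Spa}{Spa}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fc}{{\flat\circ}}

\begin{document}

\title{When is a locally surjective Frobenius surjective?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every perfectoid field of characteristic zero, we construct a stably uniform Banach algebra that is not perfectoid although its adic spectrum is a perfectoid space. In particular, tilting does not preserve affinoid spaces. We also prove that a sheafy Banach algebra $A$ with perfectoid spectrum $X$ is perfectoid if and only if the Frobenius of $A^\circ/p$ is an epimorphism of rings. When $X$ is a union of two affinoid perfectoid rational subsets, it suffices that $H^1(X,\cO_X^+)$ be killed by an element of valuation less than $p/(p-1)$, and this constant is optimal.
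\end{abstract}

\maketitle

\section{Introduction}

The simplest reason for an $\mathbf{F}_p$-algebra to be formally unramified is that its Frobenius is surjective. The relation between Frobenius and lifting properties has recently been studied without finiteness hypotheses by Datta and Olander \cite{DO} and by Carvajal-Rojas and St\"abler \cite{CS}. In \cite{CDOS}, these four authors show that Frobenius is an epimorphism exactly when the algebra is b-nil formally unramified. They also show that neither of the implications
\[
\text{Frobenius is surjective}\implies\text{Frobenius is epic}\implies\text{formally unramified}
\]
can be reversed. For the second they adapt an example of Gabber recorded in \cite{MS}.

Surjectivity of Frobenius is also the defining condition in the theory of perfectoid spaces, and there too one would like to know whether a weaker form of it is enough. Let $K$ be a perfectoid field. A uniform Banach $K$-algebra $A$ is perfectoid if the Frobenius of $A^\circ/p$ is surjective. An adic space is perfectoid if it is covered by spectra of such algebras, so that Frobenius is an epimorphism of sheaves on $\cO^+/p$. Scholze conjectured that $A$ is perfectoid as soon as $\Spa(A,A^+)$ has a rational covering by spectra of perfectoid algebras \cite[Conjecture 2.16]{SchSurvey}. Buzzard and Verberkmoes \cite{BV} found a counterexample, but their ring is not sheafy, so its spectrum is not an adic space. This left the following question.
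\begin{quote}
\emph{If $A$ is sheafy and $\Spa(A,A^+)$ is a perfectoid space, is $A$ perfectoid?}
\end{quote}
In characteristic $p$ the answer is yes, because local $p$-th roots are unique and therefore glue; see \cite{BV,KL}. In characteristic zero the question is recorded in \cite[\S 7.1]{SW}, and to our knowledge it has remained open. It is the reason why the phrase ``affinoid perfectoid space'' has two possible meanings. We show that the two meanings are different.

\begin{theorem}[Theorem \ref{thm:example}]\label{thm:intro-example}
Let $K$ be a perfectoid field of characteristic zero. There is a stably uniform, hence sheafy, Banach $K$-algebra $A$ with the following properties:
\begin{enumerate}[(a)]
\item $X=\Spa(A,A^\circ)$ is a perfectoid space. It is the union of two rational subsets whose rings of functions are perfectoid.
\item $A$ is not perfectoid.
\item The tilt $X^\flat$ is not an affinoid adic space.
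\end{enumerate}
\end{theorem}

Thus an epimorphism of sheaves is not enough. An epimorphism of rings is, and for these algebras the three conditions separated in \cite{CDOS} coincide. Call a Banach $K$-algebra $A$ \emph{locally perfectoid} if $(A,A^\circ)$ is sheafy and $\Spa(A,A^\circ)$ is a perfectoid space. Unlike \cite{BV}, we include sheafiness in this term. From now on $K$ has characteristic zero, and its valuation $v$ is normalized by $v(p)=1$.

\begin{theorem}[Theorem \ref{thm:epic}]\label{thm:intro-epic}
Let $A$ be a locally perfectoid $K$-algebra. The following are equivalent:
\begin{enumerate}[(a)]
\item $A$ is perfectoid.
\item The Frobenius of $A^\circ/p$ is an epimorphism of rings.
\item $\mathbf{F}_p\to A^\circ/p$ is b-nil formally unramified.
\item $\mathbf{F}_p\to A^\circ/p$ is formally unramified.
\end{enumerate}
\end{theorem}

For locally perfectoid $A$, the group $H^1(X,\cO_X^+)$ is killed by some power of $p$. For perfectoid $A$ it is killed by every element of positive valuation. Our last result locates the boundary between the two behaviors for spaces with two charts.

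\begin{theorem}[Theorems \ref{thm:gap} and \ref{thm:example}]\label{thm:intro-gap}
Let $A$ be locally perfectoid, and suppose that $X=\Spa(A,A^\circ)$ is a union of two rational subsets with perfectoid rings of functions. If $H^1(X,\cO_X^+)$ is killed by an element of $K^\circ$ of valuation less than $p/(p-1)$, then $A$ is perfectoid. On the other hand, for each $c>p/(p-1)$, the algebra of Theorem \ref{thm:intro-example} can be chosen so that $H^1(X,\cO_X^+)$ is killed by all elements of valuation at least $c$.
\end{theorem}

The example is built over the locus $\max(|a|,|b|)=1$ in a perfectoid bidisc. This locus is not affinoid, because its functions extend to the whole bidisc. We first adjoin power-bounded solutions of $b^nx+a^ny=\rho$ for all $n$, where $\rho\in K$ is a fixed constant. This is a form of Jouanolou's device, and it makes the space affinoid. We then adjoin approximate $p$-power roots of $a^Mx$ and $b^My$, and of the resulting error terms, with exponents $M$ that grow rapidly. This makes the space perfectoid. The main work is to show that, for $v(\rho)>p/(p-1)$, the Hartogs phenomenon of the first step survives on the tilt. The constant $p/(p-1)$ is the valuation of $\varepsilon-1$, where $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)$. It enters through the familiar calculation of Galois invariants in a Kummer tower, which goes back to Tate and Faltings; compare \cite[\S 5]{SchHodge}.

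Section \ref{sec:prelim} fixes notation and lists the results on perfectoid algebras that we use. We prove Theorem \ref{thm:intro-epic} in Section \ref{sec:epic} and the first half of Theorem \ref{thm:intro-gap} in Section \ref{sec:gap}. The example is constructed in Section \ref{sec:construction} and is shown not to be perfectoid in Section \ref{sec:not-perfectoid}. These last two sections depend only on Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

Let $K^\flat$ be the tilt of $K$, valued by $v(x)=v(x^\sharp)$. Fix $t\in K^\flat$ with $v(t)=1$, and put
\[
\varpi=(t^{1/p})^\sharp,\qquad \Lambda=\mathbf{Z}[1/p],\qquad \kappa=\frac{p}{p-1}.
\]
The word ``almost'' refers to the maximal ideal of $K^\circ$ or $K^\fc$. A Banach algebra $R$ is \emph{uniform} if its subring $R^\circ$ of power-bounded elements is bounded, and \emph{stably uniform} if all its rational localizations are uniform. Maps of Banach algebras are continuous. We use the following facts about a perfectoid $K$-algebra $R$.

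\begin{enumerate}[(P1)]
\item Tilting $R\mapsto R^\flat$ is an equivalence onto the category of perfectoid $K^\flat$-algebras. The ring $R^\fc$ is perfect. The multiplicative map $x\mapsto x^\sharp$ induces a ring isomorphism $R^\fc/t\cong R^\circ/p$, and Frobenius induces an isomorphism $R^\circ/\varpi\cong R^\circ/p$. See \cite[\S 5]{Sch}.

\item The adic spectra of $R$ and $R^\flat$ are identified, together with their rational subsets. Rational localizations of $R$ are perfectoid, and their formation commutes with tilting. The higher cohomology of $\cO^+$ on $\Spa(R,R^+)$ is almost zero. See \cite[Theorem 6.3]{Sch}.

\item A \emph{geometric point} of $R$ is a $K$-algebra map $R\to L$, where $L$ is a complete algebraically closed real valued extension of $K$. For $f$ in $R$ or $R^\flat$, we write $v(f)\geq c$ if this holds at every geometric point. For $c\in\Lambda$, it is equivalent to $f\in(t^c)^\sharp R^\circ$, respectively $f\in t^cR^\fc$. This follows from (P2), uniformity, and the maximum principle \cite[Theorem 1.3.1]{Ber}. In particular, an element of $R^\fc/t$ is determined by its values at geometric points.

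\item We write $R\{T\}$ for the perfectoid $R$-algebra with tilt $R^\flat\langle T^{1/p^\infty}\rangle$, and $R\{T^{\pm1}\}$ for the one with tilt $R^\flat\langle T^{\pm1/p^\infty}\rangle$; see \cite[Proposition 5.20]{Sch}. Thus $T$ denotes an element of the tilt. The power-bounded subring is the $p$-adic completion of the free $R^\circ$-module on the monomials $(T^j)^\sharp$, with $j\in\Lambda_{\geq0}$, respectively $j\in\Lambda$. Maps to a perfectoid $R$-algebra $R'$ correspond to elements, respectively units, of $R'^\fc$. The same holds for countably many variables.
\end{enumerate}

We also use two general results on Huber pairs over $K$. Stably uniform pairs are sheafy \cite{BV,Mih}. For a sheafy pair $(A,A^+)$, the \v Cech complex of the structure sheaf on any finite rational covering is a resolution of $A$ \cite[Theorem 2.4.23]{KL}.

Let $A$ be locally perfectoid and $X=\Spa(A,A^\circ)$. A rational subset of $X$ contained in an affinoid open subset is rational in that subset. By (P2), $X$ therefore has a finite covering by rational subsets $U_i$ with $\cO_X(U_i)$ perfectoid, and their intersections have the same property. Given such a covering, let $C^\bullet$ be the alternating \v Cech complex
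\[
C^0=\prod_i\cO_X(U_i)^\circ\xrightarrow{\ d\ }C^1=\prod_{i<j}\cO_X(U_i\cap U_j)^\circ\longrightarrow\cdots,
\qquad (ds)_{ij}=s_i-s_j.
\]

\begin{lemma}\label{lem:cech}
The algebra $A$ is uniform and $H^0(C^\bullet)=A^\circ$. The module $H^1(C^\bullet)$ is killed by a power of $p$, and it is almost isomorphic to $H^1(X,\cO_X^+)$.
\end{lemma}

\begin{proof}
The complex of Banach spaces $C^\bullet[1/p]$ resolves $A$. By the open mapping theorem, $A$ carries the topology induced from $C^0[1/p]$, and $dC^0$ is open in the space of $1$-cocycles. The first fact shows that $A^\circ=A\cap C^0$ is bounded. The second shows that a power of $p$ kills $H^1(C^\bullet)$. The last assertion follows from (P2), since $\cO_X^+(U)\subset\cO_X(U)^\circ$ is an almost equality for rational $U$.
\end{proof}

\section{Characterizing Perfectoid Algebras by Epic Frobenius}\label{sec:epic}

An $\mathbf{F}_p$-algebra $S$ is \emph{b-nil formally unramified} if two ring maps $S\to B$ are equal whenever they agree modulo an ideal all of whose elements have $p$-th power zero. By \cite[Theorem 1.1]{CDOS}, this holds if and only if the Frobenius of $S$ is an epimorphism.

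\begin{theorem}\label{thm:epic}
Let $A$ be a locally perfectoid $K$-algebra. The following are equivalent:
\begin{enumerate}[(a)]
\item $A$ is perfectoid.
\item The Frobenius of $A^\circ/p$ is an epimorphism of rings.
\item $\mathbf{F}_p\to A^\circ/p$ is b-nil formally unramified.
\item $\mathbf{F}_p\to A^\circ/p$ is formally unramified.
\end{enumerate}
\end{theorem}

\begin{proof}
We have (a)$\implies$(b) because surjections are epimorphisms. The equivalence of (b) and (c) was just recalled, and (c)$\implies$(d) is immediate from the definition.

(d)$\implies$(a): We show that the successive obstructions to gluing local $p$-th roots are derivations. The map $A^\circ/p\to C^0/p$ is injective. Let $S\subset C^0/\varpi$ be the preimage of $A^\circ/p$ under the Frobenius isomorphism $C^0/\varpi\cong C^0/p$. Then $S\cong A^\circ/p$, so every derivation on $S$ is zero. Since $A$ is uniform, it is enough to show that each element of $S$ lifts to $A^\circ$.

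Make $C^1$ a $C^0$-algebra through the first index. Then
\begin{equation}\label{eq:leibniz}
d(ss')=s\,ds'+s'\,ds-ds\,ds'.
\end{equation}
Hence $Z_r=\{s\in C^0: ds\in\varpi^rC^1\}$ is a subring of $C^0$ for every $r\geq0$. We claim that each element of $S$ lifts to $Z_r$, for all $r\geq1$. For $r=1$, any lift $s$ satisfies $(ds)^p\equiv d(s^p)\equiv0$ modulo $p$, so $ds\in\varpi C^1$.

Assume the claim for $r$, and put
\[
N=C^1\big/\big(\varpi C^1+\varpi^{1-r}dZ_{r-1}\big).
\]
For $s\in Z_r$ and $s'\in Z_{r-1}$, formula \eqref{eq:leibniz} gives $s\,ds'\equiv d(ss')$ modulo $\varpi^r$. So $N$ is a module over the image of $Z_r$ in $C^0/\varpi$, and hence over $S$. Define $\partial\colon S\to N$ by $\partial(\bar s)=\varpi^{-r}ds$, where $s\in Z_r$ lifts $\bar s$. Two such lifts differ by an element of $\varpi Z_{r-1}$, so $\partial$ is well defined. It is a derivation by \eqref{eq:leibniz}, and therefore it is zero. This says that $ds\equiv\varpi\,ds'$ modulo $\varpi^{r+1}$ for some $s'\in Z_{r-1}$. Then $s-\varpi s'$ is a lift of $\bar s$ to $Z_{r+1}$, which proves the claim.

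By Lemma \ref{lem:cech}, some $\varpi^k$ kills $H^1(C^\bullet)$. Lift $\bar s\in S$ to $s\in Z_{k+1}$. Then $\varpi^{-1}ds=ds'$ for some $s'\in C^0$, and $s-\varpi s'\in A^\circ$ lifts $\bar s$.
\end{proof}

\section{Some Consequences of Small Torsion}\label{sec:gap}

The map $x\mapsto x^\sharp$ is additive only modulo $p$. Nevertheless, it allows us to compare a perfectoid algebra with its tilt up to valuation $\kappa$.

\begin{lemma}\label{lem:sharp}
Let $R$ be a perfectoid $K$-algebra, let $x,y\in R^\fc$, and let $0\leq c\leq\kappa$.
\begin{enumerate}[(a)]
\item If $v(y)\geq c$, then $v\big((x+y)^\sharp-x^\sharp-y^\sharp\big)\geq1+c/p$.
\item If $v(x^\sharp-y^\sharp)\geq c$, then $v(x-y)\geq c$.
\item If $c<\kappa$, then for every $f\in R^\circ$ there is $z\in R^\fc$ with $v(f-z^\sharp)\geq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $x_1=(x^{1/p})^\sharp$ and $y_1=(y^{1/p})^\sharp$. Then $((x+y)^{1/p})^\sharp\equiv x_1+y_1$ modulo $p$. Taking $p$-th powers gives $(x+y)^\sharp\equiv x^\sharp+y^\sharp$ modulo $(p^2,py_1)$. Now use $1+c/p\leq\kappa\leq2$.

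(b) Suppose that $v(x-y)=c_0<c$ at some geometric point. Since $c_0<\kappa$, we have $1+c_0/p>c_0$. By (a), $v(x^\sharp-y^\sharp)=c_0$ at that point, a contradiction.

(c) Put $c_0=0$ and $c_{k+1}=1+c_k/p$, so that $c_k\in\Lambda$ increases to $\kappa$. Suppose $v(f-z^\sharp)\geq c_k$. By (P1) there is $y\in t^{c_k}R^\fc$ with $v(f-z^\sharp-y^\sharp)\geq c_k+1$. By (a), $v(f-(z+y)^\sharp)\geq c_{k+1}$. We conclude by induction.
\end{proof}

\begin{theorem}\label{thm:gap}
Let $A$ be a locally perfectoid $K$-algebra and $X=\Spa(A,A^\circ)$. Then $A$ is perfectoid in each of the following situations:
\begin{enumerate}[(a)]
\item $H^1(X,\cO_X^+)$ is killed by an element of $K^\circ$ of valuation less than $1/(p-1)$.
\item $X$ is a union of two rational subsets with perfectoid rings of functions, and $H^1(X,\cO_X^+)$ is killed by an element of $K^\circ$ of valuation less than $p/(p-1)$.
\end{enumerate}
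\end{theorem}

\begin{proof}
(a) By Lemma \ref{lem:cech}, we can choose positive $c,\eta\in\Lambda$ such that $(t^c)^\sharp$ kills $H^1(C^\bullet)$, $c+\eta<1/(p-1)$ and $p\eta\leq1$. Put $\delta=(t^\eta)^\sharp$, and let $f\in A^\circ$. By Lemma \ref{lem:sharp}(c), there are $z_i\in\cO_X(U_i)^\fc$ with $v(f-z_i^\sharp)\geq p(c+\eta)$. By Lemma \ref{lem:sharp}(b), $v(z_i-z_j)\geq p(c+\eta)$ on $U_i\cap U_j$. Since $c+\eta\leq1$, the elements $s_i=(z_i^{1/p})^\sharp$ satisfy $v(s_i-s_j)\geq c+\eta$. Thus $ds=\delta\,ds'$ for some $s'\in C^0$. The element $g_0=s-\delta s'$ lies in $A^\circ$, and $f=g_0^p+\delta^pf_1$ with $f_1\in A^\circ$. Repeating this with $f_1$, and so on, we get $f\equiv(g_0+\delta g_1+\delta^2g_2+\cdots)^p$ modulo $p$. So $A$ is perfectoid.

(b) Let $P_1$, $P_2$ and $P_{12}$ be the rings of functions on the two subsets and on their intersection. Put
\[
H=\operatorname{coker}(P_1^\circ\oplus P_2^\circ\to P_{12}^\circ),\qquad
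H'=\operatorname{coker}(P_1^\fc\oplus P_2^\fc\to P_{12}^\fc).
\]
By Lemma \ref{lem:cech}, $H=H^1(C^\bullet)$ is killed by $(t^c)^\sharp$ for some $c\in\Lambda$ with $0<c<\kappa$. Put $c'=1+c/p$, so that $c<c'<\kappa$.

Let $g\in P_{12}^\fc$, and write $(t^cg)^\sharp=s_1-s_2$ with $s_i\in P_i^\circ$. Choose $z_i\in P_i^\fc$ with $v(s_i-z_i^\sharp)\geq c'$. By Lemma \ref{lem:sharp}(a), $v\big(z_1^\sharp-(z_2+t^cg)^\sharp\big)\geq c'$. By Lemma \ref{lem:sharp}(b),
\[
t^cg=z_1-z_2+t^{c'-c}\cdot t^cg'\qquad\text{for some }g'\in P_{12}^\fc.
\]
Iterating and summing the resulting series shows that $t^c$ kills $H'$. Since the three rings are perfect, every $t^{c/p^k}$ kills $H'$ as well. Hence $H/pH\cong H'/tH'$ is almost zero. As $p^2H=0$, the module $H$ is almost zero, and (a) applies.
\end{proof}

\section{A Stably Uniform Algebra with Perfectoid Spectrum}\label{sec:construction}

Fix a non-zero $\pi\in K^\flat$ with $v(\pi)\geq\kappa$ and a power $q\geq1$ of $p$. Put $\tau=t^{1/q}$. For integers $n,i\geq1$, set
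\[
D_{n,0}=-n,\qquad D_{n,i}=2nq\,p^{\,n+i+2},\qquad M_{n,i}=D_{n,i}-D_{n,i-1}>0.
\]
For a perfectoid $K$-algebra $R$, consider the unknowns
\[
a,\ b,\ \lambda,\ \alpha_{n,i},\ \beta_{n,i}\in R^\fc\quad(n,i\geq1),
\qquad x_{n,i},\ y_{n,i}\in R^\circ\quad(n\geq1,\ i\geq0),
\]
subject to the equations
\begin{align}
(b^n)^\sharp x_{n,0}+(a^n)^\sharp y_{n,0}&=(\pi\lambda)^\sharp,\tag{$\mathrm{E}_n$}\\
(a^{M_{n,i}})^\sharp x_{n,i-1}&=\alpha_{n,i}^\sharp+p\,x_{n,i},\tag{$\mathrm{A}_{n,i}$}\\
(b^{M_{n,i}})^\sharp y_{n,i-1}&=\beta_{n,i}^\sharp+p\,y_{n,i}.\tag{$\mathrm{B}_{n,i}$}
\end{align}
Let $\cS(R)$ be the set of solutions in which at least one of $a,b$ is a unit of $R^\fc$. Let $\cS^\tau(R)\subset\cS(R)$ be the set of those with $\lambda=\tau$. Both are functors of $R$. Only $\cS^\tau$ is needed in this section.

The system is symmetric under the exchange of $(a,\alpha,x)$ with $(b,\beta,y)$. By (P1), once $a$ and $x_{n,i-1}$ are given, the values of $\alpha_{n,i}$ for which $(\mathrm{A}_{n,i})$ can be solved form one coset of $tR^\fc$, and each of them determines $x_{n,i}$.

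\begin{lemma}\label{lem:charts}
The subfunctors of $\cS^\tau$ on which $a$, $b$, or both are units are represented by perfectoid $K$-algebras $P_a$, $P_b$ and $P_{ab}$, respectively. The following statements hold, as do those obtained by exchanging $a$ and $b$.
\begin{enumerate}[(a)]
\item The map $P_a\to P_{ab}$ is isometric for the spectral norms, and it identifies $P_{ab}^\circ$ with the $p$-adic completion of $P_a^\circ[1/b^\sharp]$.
\item For each $F\in P_a^\fc$ there is a finite set of unknowns whose values at a solution $\xi$ determine $F(\xi)$ modulo $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_a=K\{a^{\pm1},b,\alpha_{n,i},T_{n,i}: n,i\geq1\}$. We construct a universal solution over $P_a$. When $a$ is a unit, the equations $(\mathrm{A}_{n,i})$ have a unique power-bounded solution for arbitrary values of the $\alpha_{n,i}$, namely
\[
x_{n,i}=\sum_{k>i}p^{k-i-1}\big(\alpha_{n,k}\,a^{D_{n,i}-D_{n,k}}\big)^\sharp.
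\]
Then $(\mathrm{E}_n)$, with $\lambda=\tau$, determines $y_{n,0}$.

Suppose that $y_{n,i-1}$ has been constructed and involves only $a$, $b$, the $\alpha_{n,k}$, and $T_{n,1},\dots,T_{n,i-1}$. By (P4), there is a finite sum $\gamma_{n,i}\in P_a^\fc$ of monomials in these variables such that $\gamma_{n,i}^\sharp\equiv(b^{M_{n,i}})^\sharp y_{n,i-1}$ modulo $p$. Put
\[
\beta_{n,i}=\gamma_{n,i}+tT_{n,i},
\]
and define $y_{n,i}$ by $(\mathrm{B}_{n,i})$. This gives a solution over $P_a$.

Conversely, take any solution in $\cS^\tau(R)$ with $a$ a unit. By induction on $i$, the formula $T_{n,i}=(\beta_{n,i}-\gamma_{n,i})/t$ assigns to each $T_{n,i}$ a value in $R^\fc$. The resulting map $P_a\to R$ is the only one that induces the given solution. The same formula shows that each $T_{n,i}$ is determined by finitely many unknowns. This proves (b), because an element of $P_a^\fc/t$ is a finite sum of monomials. Finally, $P_{ab}=K\{a^{\pm1},b^{\pm1},\alpha_{n,i},T_{n,i}\}$, so (a) follows from (P4).
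\end{proof}

We regard $P_a$ and $P_b$ as closed subalgebras of $P_{ab}$, and we define
\[
A=P_a\cap P_b.
\]
This is a uniform Banach $K$-algebra with $A^\circ=P_a^\circ\cap P_b^\circ$. Put $f=a^\sharp$, $g=b^\sharp$ and $\rho=(\pi\tau)^\sharp\in K^\times$. The elements $f$, $g$, $x_{n,0}$ and $y_{n,0}$ lie in $A^\circ$, and
\begin{equation}\label{eq:unit}
g^nx_{n,0}+f^ny_{n,0}=\rho\qquad\text{for all }n\geq1.
\end{equation}
In particular, $f$ and $g$ generate the unit ideal of $A$. So $X=\Spa(A,A^\circ)$ is covered by the rational subsets $U=\{|g|\leq|f|\}$ and $V=\{|f|\leq|g|\}$.

\begin{proposition}\label{prop:locally-perfectoid}
We have $\cO_X(U)=P_a$, $\cO_X(V)=P_b$ and $\cO_X(U\cap V)=P_{ab}$. The algebra $A$ is stably uniform, and hence it is locally perfectoid. Every element of $K^\circ$ of valuation greater than $v(\pi)+1/q$ kills $H^1(X,\cO_X^+)$.
\end{proposition}

\begin{proof}
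We first show that
\begin{equation}\label{eq:cousin}
\rho P_{ab}^\circ\subset P_a^\circ+P_b^\circ.
\end{equation}
Let $h\in P_{ab}^\circ$. By Lemma \ref{lem:charts}(a), for large $n$ we have $g^nh\in P_a^\circ+p\rho P_{ab}^\circ$ and $f^nh\in P_b^\circ+p\rho P_{ab}^\circ$. By \eqref{eq:unit}, $\rho h\in P_a^\circ+P_b^\circ+p\rho P_{ab}^\circ$. Iterating and using completeness gives \eqref{eq:cousin}.

Next, $P_a^\circ$ is the $p$-adic completion of $A^\circ[1/f]$. Both rings are $p$-torsion free, so it suffices to show that $A^\circ[1/f]\to P_a^\circ$ is bijective modulo $p$. It is injective modulo $p$ because $A\to P_a$ is isometric. Given $h\in P_a^\circ$, we have $f^nh\in P_b^\circ+p\rho P_{ab}^\circ$ for large $n$. By \eqref{eq:cousin}, there is $h'\in P_a^\circ$ with $f^nh-ph'\in P_b^\circ$. This element lies in $A^\circ$, which proves surjectivity modulo $p$.

Dividing \eqref{eq:unit} by $f^n$ shows that, for every $A^\circ$-algebra $B_0$,
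\begin{equation}\label{eq:lattices}
\rho B_0[1/f]\subset B_0[g/f]\subset B_0[1/f].
\end{equation}
With $B_0=A^\circ$, this gives $\cO_X(U)=A\langle g/f\rangle=P_a$. By symmetry, $\cO_X(V)=P_b$. With $B_0=P_b^\circ$, it gives $\cO_X(U\cap V)=P_{ab}$.

Now let $W\subset X$ be rational, let $B=\cO_X(W)$, and let $B_0\subset B$ be a ring of definition containing the image of $A^\circ$. The ring $B\langle g/f\rangle=\cO_X(W\cap U)$ is a rational localization of $P_a$, so it is uniform by (P2). By \eqref{eq:lattices}, it is the completion of $B[1/f]$ for the topology with ring of definition $B_0[1/f]$. The same applies with $f$ and $g$ exchanged. Hence there is an integer $k$ such that, for all $h\in B^\circ$, the images of $p^kh$ in $B[1/f]$ and $B[1/g]$ lie in $B_0[1/f]$ and $B_0[1/g]$. For large $n$, depending on $h$, both $f^np^kh$ and $g^np^kh$ then lie in $B_0$. By \eqref{eq:unit}, $\rho p^kh\in B_0$. Thus $B$ is uniform.

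So $A$ is stably uniform, hence sheafy, and $X=U\cup V$ is a perfectoid space. The last assertion follows from \eqref{eq:cousin} and Lemma \ref{lem:cech}.
\end{proof}

\section{A Locally Perfectoid Algebra that is not Perfectoid}\label{sec:not-perfectoid}

We keep the notation of Section \ref{sec:construction}. We will exhibit a circle in $X$ such that every function on $X^\flat$, restricted to the circle, extends to a disc. The function $y_{1,0}$ on $X$ will not extend.

The equations have two commuting symmetries. Let $\xi\in\cS(R)$.
\begin{itemize}
\item For a unit $\mu\in R^\fc$, define $\mu\cdot\xi$ by multiplying $a,b$ by $\mu$, multiplying $\alpha_{n,i},\beta_{n,i}$ by $\mu^{D_{n,i}}$, multiplying $x_{n,i},y_{n,i}$ by $(\mu^{D_{n,i}})^\sharp$, and fixing $\lambda$.
\item For any $\mu\in R^\fc$, define $\mu*\xi$ by fixing $a,b$, multiplying $\lambda,\alpha_{n,i},\beta_{n,i}$ by $\mu$, and multiplying $x_{n,i},y_{n,i}$ by $\mu^\sharp$.
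\end{itemize}

A \emph{subsystem of level $N\geq0$} is a finite set $\Sigma$ consisting of $(\mathrm{E}_1),\dots,(\mathrm{E}_N)$ and, for each $n\leq N$, possibly empty initial segments of the sequences $(\mathrm{A}_{n,i})_{i\geq1}$ and $(\mathrm{B}_{n,i})_{i\geq1}$. Its unknowns are $a,b,\lambda$ and those occurring in its equations. Let $\cS_\Sigma(R)$ be the set of its solutions in which $a$ or $b$ is a unit. The two symmetries act on it. The restriction map $\cS(R)\to\cS_\Sigma(R)$ is surjective, because the remaining equations can be solved one at a time. For the same reason, we may fix $\xi_1\in\cS(K)$ with
\[
a=1,\qquad b=0,\qquad\lambda=1,\qquad x_{n,0}=0,\qquad y_{n,0}=\pi^\sharp\qquad(n\geq1).
\]
We also write $\xi_1$ for its restriction to any subsystem.

\begin{definition}
Let $e,w\in\Lambda$. A \emph{form of type $(e,w)$} on $\Sigma$ is a natural transformation $r\colon\cS_\Sigma(R)\to R^\fc/t$ of set-valued functors on perfectoid $K$-algebras such that
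\[
r(\mu\cdot\xi)=\mu^e\,r(\xi)\qquad\text{and}\qquad r(\mu*\xi)=\mu^w\,r(\xi)
\]
for all $\xi\in\cS_\Sigma(R)$ and all units $\mu\in R^\fc$.
\end{definition}

Our first lemma is a version of Hartogs' theorem.

\begin{lemma}\label{lem:hartogs}
Let $\Sigma$ have level $N$, and let $r$ be a form of type $(e,w)$ on $\Sigma$. If $e+2Nw<0$, then $r=0$.
\end{lemma}

\begin{proof}
By (P3), it suffices to show that $r(\xi)=0$ for $\xi\in\cS_\Sigma(L)$, where $L$ is a complete algebraically closed extension of $K$. By symmetry, we may assume that $a(\xi)$ is a unit. Put $\ell=2N$ and $Q=L\{Z_1,Z_2\}$. Let $\phi\colon Q\to L$ be given by $Z_1\mapsto1$ and $Z_2\mapsto b(\xi)$. Call an element of $Q^\circ$ or $Q^\fc$ homogeneous of degree $m$ if all its monomials have total degree $m$. The map $\sharp$ preserves this property, since $z^\sharp$ is a limit of $p^k$-th powers of arbitrary lifts of $z^{1/p^k}$ modulo $t$.

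We construct a solution $\sigma$ of the equations of $\Sigma$ over $Q$ with $\phi(\sigma)=\xi$, in which each unknown with index $(n,i)$ is homogeneous of degree $D_{n,i}+\ell$. Start with
\[
a=a(\xi)Z_1,\qquad b=Z_2,\qquad\lambda=\lambda(\xi)Z_1^\ell,\qquad x_{n,0}=x_{n,0}(\xi)\,(Z_1^{\ell-n})^\sharp.
\]
Define $y_{n,0}$ by $(\mathrm{E}_n)$. It lies in $Q^\circ$ because $\ell-n\geq n$. It has degree $\ell-n$, and $\phi$ sends it to $y_{n,0}(\xi)$.

Suppose that $(\mathrm{A}_{n,i})\in\Sigma$ and that $x_{n,i-1}$ has been constructed. Choose $\alpha_{n,i}\in Q^\fc$, homogeneous of degree $D_{n,i}+\ell$, with $\alpha_{n,i}^\sharp\equiv(a^{M_{n,i}})^\sharp x_{n,i-1}$ modulo $p$. Its image under $\phi$ is congruent to $\alpha_{n,i}(\xi)$ modulo $t$. After adding an $L^\fc$-multiple of $tZ_1^{D_{n,i}+\ell}$, we may assume that the two are equal. Then $(\mathrm{A}_{n,i})$ defines $x_{n,i}$, with the required degree and image. The equations $(\mathrm{B}_{n,i})$ are treated in the same way.

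The solution $\sigma$ gives points of $\cS_\Sigma$ over $L\{Z_1^{\pm1},Z_2\}$ and over $L\{Z_1,Z_2^{\pm1}\}$, and these agree over $L\{Z_1^{\pm1},Z_2^{\pm1}\}$. Applying $r$, we obtain a Laurent polynomial $h$ with no negative power of $Z_2$ and no negative power of $Z_1$. Thus
\[
h\in(L^\fc/t)\big[Z_1^{1/p^\infty},Z_2^{1/p^\infty}\big].
\]
For a unit $\mu\in L^\fc$, the substitution $(Z_1,Z_2)\mapsto(\mu Z_1,\mu Z_2)$ carries $\sigma$ to $\mu\cdot(\mu^\ell*\sigma)$. Hence $h(\mu Z_1,\mu Z_2)=\mu^{e+\ell w}h(Z_1,Z_2)$. The residue field of $L^\flat$ is infinite and $e+\ell w<0$. So for each $m\in\Lambda_{\geq0}$ we can choose $\mu$ with $\mu^m-\mu^{e+\ell w}$ a unit. It follows that $h=0$. Since $\phi$ factors through $L\{Z_1^{\pm1},Z_2\}$, we get $r(\xi)=0$.
\end{proof}

The next lemma is the step that has no analog in characteristic $p$.

\begin{lemma}\label{lem:kummer}
Let $L$ be a complete algebraically closed extension of $K$. Let $\psi\colon R^\circ\to R^\fc/t$ be a natural transformation of set-valued functors on perfectoid $L$-algebras. Then $\psi(h)=\psi(0)$ for every $h\in L^\circ$ with $v(h)\geq\kappa$.
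\end{lemma}

\begin{proof}
Over $L\{T\}$, write $\psi(T^\sharp)=\sum_jc_jT^j$, a finite sum with $c_j\in L^\fc/t$. Let $\varepsilon\in L^\flat$ be a compatible system $(1,\zeta_p,\zeta_{p^2},\dots)$ of primitive roots of unity. Then $\varepsilon^\sharp=1$ and
\[
v(\varepsilon-1)=\lim_k p^k\,v(\zeta_{p^k}-1)=\kappa.
\]
The automorphism $T\mapsto\varepsilon T$ of $L\{T\}$ fixes $T^\sharp$. By naturality, $(\varepsilon^j-1)c_j=0$ for all $j$. Write $j>0$ as $mp^k$, with $k\in\mathbf{Z}$ and $m$ a positive integer prime to $p$. Then $v(\varepsilon^j-1)=p^k\kappa\leq j\kappa$.

Since $L$ is algebraically closed, $h=\eta^\sharp$ for some $\eta\in L^\fc$. For $j>0$ we have $v(\eta^j)\geq j\kappa$, so $c_j\eta^j=0$. Specializing $T$ to $\eta$ and to $0$ gives $\psi(h)=c_0=\psi(0)$.
\end{proof}

For a subsystem $\Sigma$, let $\delta_\Sigma\in\Lambda$ be the sum of the numbers $p^{-(n+i+2)}$, one for each equation $(\mathrm{A}_{n,i})$ or $(\mathrm{B}_{n,i})$ in $\Sigma$. Then
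\[
\delta_\Sigma<2\sum_{n,i\geq1}p^{-(n+i+2)}=\frac{2}{p^2(p-1)^2}\leq\frac12.
\]

\begin{proposition}\label{prop:estimate}
Let $r$ be a form of type $(e,w)$ on a subsystem $\Sigma$, with $e<0$ and $w\leq q$. Then $r(\xi_1)\in K^\fc/t$ is divisible by $t^{1-\delta_\Sigma}$.
\end{proposition}

\begin{proof}
We use induction on the number of equations in $\Sigma$. Let $N$ be its level. If $N=0$, then $r=0$ by Lemma \ref{lem:hartogs}. Assume $N\geq1$.

\smallskip
\emph{Case 1: $\Sigma$ contains no equation $(\mathrm{A}_{N,i})$ or $(\mathrm{B}_{N,i})$.}
Let $\Sigma'$ be obtained by removing $(\mathrm{E}_N)$. Since $a$ or $b$ is a unit, every $\xi\in\cS_{\Sigma'}(R)$ extends to a solution $(\xi,x,y)$ of $\Sigma$ in which $x=x_{N,0}$ and $y=y_{N,0}$ lie in $\pi^\sharp R^\circ$. We claim that $r(\xi,x,y)$ does not depend on the choice of such an extension.

By (P3), we may assume that $R=L$ is a complete algebraically closed field. Any other such extension has the form
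\[
\xi_h=\big(\xi,\ x+(a^N)^\sharp h,\ y-(b^N)^\sharp h\big)\qquad\text{with }h\in\pi^\sharp L^\circ.
\]
The same formula defines a solution for every power-bounded element $h$ of every perfectoid $L$-algebra. As $v(\pi)\geq\kappa$, the claim follows from Lemma \ref{lem:kummer} applied to $\psi(h)=r(\xi_h)$.

Hence $r'(\xi)=r(\xi,x,y)$ is a natural transformation. Both symmetries preserve the condition $x,y\in\pi^\sharp R^\circ$, so $r'$ is a form of type $(e,w)$ on $\Sigma'$. We have $r'(\xi_1)=r(\xi_1)$ by the choice of $\xi_1$, and $\delta_{\Sigma'}=\delta_\Sigma$. The induction hypothesis finishes this case.

\smallskip
\emph{Case 2: $\Sigma$ contains an equation $(\mathrm{A}_{N,i})$ or $(\mathrm{B}_{N,i})$.}
The argument is the same for both, so suppose that it contains $(\mathrm{A}_{N,i})$, with $i$ maximal. Let $\Sigma'$ be obtained by removing this equation. Put
\[
D=D_{N,i},\qquad d=\frac{2Nq}{D}=p^{-(N+i+2)}=\delta_\Sigma-\delta_{\Sigma'}.
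\]
A point of $\cS_\Sigma(R)$ is a pair $(\xi,\alpha)$, where $\xi\in\cS_{\Sigma'}(R)$ and $\alpha=\alpha_{N,i}$ lies in a coset of $tR^\fc$ determined by $\xi$. Thus $(\xi,\alpha+tY)$ is a point over $R\{Y\}$, and we can write
\[
r(\xi,\alpha+tY)=\sum_{j\in\Lambda_{\geq0}}r_j(\xi,\alpha)\,Y^j\ \in\ (R^\fc/t)\big[Y^{1/p^\infty}\big].
\]
Each $r_j$ is natural, and $r_0=r$. The two symmetries multiply $\alpha+tY$ by $\mu^D$ and by $\mu$, respectively. Comparing coefficients, we see that $r_j$ is a form of type $(e-jD,\,w-j)$ on $\Sigma$. For $j\geq d$ we have
\[
(e-jD)+2N(w-j)<-dD+2Nq=0.
\]
By Lemma \ref{lem:hartogs}, $r_j=0$ for all $j\geq d$. We may therefore define
\begin{equation}\label{eq:interpolation}
\Phi_\xi(T)=\sum_{j<d}t^{d-j}\,r_j(\xi,\alpha)\,(T-\alpha)^j\ \in\ (R^\fc/t)\big[T^{1/p^\infty}\big].
\end{equation}

This polynomial does not depend on $\alpha$. To see this, consider the $R^\fc$-linear map
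\[
I_\alpha\colon G(Y)\longmapsto t^d\,G\big((T-\alpha)/t\big)
\]
from the polynomials of degree at most $d$ in $R^\fc[Y^{1/p^\infty}]$ to $R^\fc[T^{1/p^\infty}]$. For $u\in R^\fc$ we have $I_{\alpha+tu}(G(Y+u))=I_\alpha(G(Y))$. This identity persists modulo $t$. Now \eqref{eq:interpolation} is the image of $r(\xi,\alpha+tY)$ under $I_\alpha$. By naturality, replacing $\alpha$ by $\alpha+tu$ in $r(\xi,\alpha+tY)$ amounts to substituting $Y+u$ for $Y$. This proves the independence.

Write $\Phi_\xi(T)=\sum_js_j(\xi)T^j$. Each $s_j$ is then a natural transformation on $\cS_{\Sigma'}$. From \eqref{eq:interpolation} and the types of the $r_j$, we get
\[
\Phi_{\mu\cdot\xi}(\mu^DT)=\mu^e\,\Phi_\xi(T),\qquad\Phi_{\mu*\xi}(\mu T)=\mu^w\,\Phi_\xi(T)
\]
for units $\mu$. So $s_j$ is a form of type $(e-jD,\,w-j)$ on $\Sigma'$. Since $j\geq0$, the induction hypothesis applies, and every $s_j(\xi_1)$ is divisible by $t^{1-\delta_{\Sigma'}}$. Setting $T=\alpha=\alpha_{N,i}(\xi_1)$ in \eqref{eq:interpolation} gives
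\[
t^d\,r(\xi_1)=\sum_js_j(\xi_1)\,\alpha^j\qquad\text{in }K^\fc/t.
\]
Hence $r(\xi_1)$ is divisible by $t^{1-\delta_{\Sigma'}-d}=t^{1-\delta_\Sigma}$.
\end{proof}

We now return to $X$. Put
\[
\Gamma=P_a^\fc\cap P_b^\fc\subset P_{ab}^\fc.
\]
This is a perfect ring, and $\cO(X^\flat)=\Gamma[1/t]$. By Lemma \ref{lem:charts} and Yoneda's lemma, its elements are the natural transformations $\cS^\tau(R)\to R^\fc$. We say that $F\in\Gamma$ has \emph{degree} $e$ if $F(\mu\cdot\xi)=\mu^eF(\xi)$ for all $\xi$ and all units $\mu$. Let
\[
\xi_0=\tau*\xi_1\in\cS^\tau(K).
\]
The variable $\lambda$ lets us turn elements of $\Gamma$ into forms whose second index is always $q$.

\begin{lemma}\label{lem:homogenize}
Let $G\in t^\eta\Gamma$ have degree $e$, where $\eta\in\Lambda$ is positive. Then there is a form $r$ of type $(e,q)$ on some subsystem such that $r(\xi_1)\equiv G(\xi_0)$ modulo $t$.
\end{lemma}

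\begin{proof}
For a perfectoid field $L\supset K$ and $\xi\in\cS(L)$, define $r(\xi)\in L^\fc/t$ by
\begin{equation}\label{eq:homogenize}
r(\xi)=
\begin{cases}
\lambda^q\,G\big((\tau/\lambda)*\xi\big)&\text{if }v(\lambda)\leq v(\tau),\\
0&\text{if }v(\lambda)\geq v(\tau).
\end{cases}
\end{equation}
The two formulas agree when $v(\lambda)=v(\tau)$, since $\tau^q=t$. We claim that for every $R$ and every $\xi\in\cS(R)$ there is an element $r(\xi)\in R^\fc/t$ whose values at geometric points are given by \eqref{eq:homogenize}.

Let $R'$ be the rational localization of $R$ with tilt $R^\flat\langle\tau/\lambda\rangle$. Then $\xi'=(\tau/\lambda)*\xi$ lies in $\cS^\tau(R')$. The closure of the image of $R^\fc[\tau/\lambda]$ in $R'^\flat$ is open, so it contains $t^mR'^\fc$ for some $m$. Taking $p^k$-th roots with $m/p^k\leq\eta$, we see that the closure of the image of $R^\fc[(\tau/\lambda)^{1/p^k}]$ contains $G(\xi')$. Thus there is a finite sum with
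\[
G(\xi')\equiv\sum_{j\in\Lambda_{\geq0}}c_j\,(\tau/\lambda)^j\pmod{tR'^\fc},\qquad c_j\in R^\fc.
\]
Put $r(\xi)=\sum_{j<q}c_j\tau^j\lambda^{q-j}$. At a geometric point with $v(\lambda)\geq v(\tau)$, each term is divisible by $t$. A geometric point with $v(\lambda)\leq v(\tau)$ factors through $R'$. There, $\lambda^q(\tau/\lambda)^j=t(\tau/\lambda)^{j-q}$ is divisible by $t$ for $j\geq q$, so $r(\xi)\equiv\lambda^qG(\xi')$. This proves the claim.

By (P3), $r(\xi)$ is unique, and its remaining properties can be read from \eqref{eq:homogenize}. It is natural in $R$. For units $\mu$, it satisfies $r(\mu\cdot\xi)=\mu^er(\xi)$ and $r(\mu*\xi)=\mu^qr(\xi)$. By Lemma \ref{lem:charts}(b), applied on both charts, there is a subsystem $\Sigma$ whose unknowns determine the value of $G$ modulo $t$. They then determine the value of $r$. Since $\cS(R)\to\cS_\Sigma(R)$ is surjective, $r$ descends to a form of type $(e,q)$ on $\Sigma$. Finally, $\lambda(\xi_1)=1$, so $r(\xi_1)\equiv G(\xi_0)$.
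\end{proof}

The point $Z\cdot\xi_0\in\cS^\tau(K\{Z^{\pm1}\})$ has $a=Z$ and $b=0$. It corresponds to a map
\[
\iota\colon P_a\longrightarrow K\{Z^{\pm1}\},
\]
which is the circle announced at the start of this section.

\begin{proposition}\label{prop:disc}
The map $\iota^\flat$ sends $\Gamma$ into $K\{Z\}^\fc$.
\end{proposition}

\begin{proof}
Let $F\in\Gamma$. For $\xi\in\cS^\tau(R)$, expand
\[
F(Z\cdot\xi)=\sum_{e\in\Lambda}F_e(\xi)\,Z^e\ \in\ R\{Z^{\pm1}\}^\fc.
\]
Each $F_e$ is natural, so it belongs to $\Gamma$. The substitution $Z\mapsto\mu Z$ shows that it has degree $e$. We must prove that $F_e(\xi_0)=0$ for $e<0$.

For $k\geq0$, the element $G=(tF_e)^{1/p^k}\in t^{1/p^k}\Gamma$ has degree $e/p^k<0$. By Lemma \ref{lem:homogenize} and Proposition \ref{prop:estimate}, $v(G(\xi_0))\geq1/2$. Therefore $v(F_e(\xi_0))\geq p^k/2-1$ for every $k$, and $F_e(\xi_0)=0$.
\end{proof}

\begin{theorem}\label{thm:example}
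The Banach $K$-algebra $A$ is stably uniform, and $X=\Spa(A,A^\circ)$ is the union of two rational subsets with perfectoid rings of functions. However, $A$ is not perfectoid and $X^\flat$ is not affinoid. For any $c>p/(p-1)$, one can choose $\pi$ and $q$ so that $H^1(X,\cO_X^+)$ is killed by all elements of valuation at least $c$.
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{prop:locally-perfectoid}. So is the last, because the value group of $K$ is dense in $\mathbf{R}$ and we can arrange $\kappa\leq v(\pi)<c-1/q$.

Suppose that $A$ is perfectoid. Then $A^\fc$ maps to $\Gamma$ by functoriality of tilting. By (P1), every element of $A^\circ$ is a convergent sum $\sum_{k\geq0}p^kF_k^\sharp$ with $F_k\in A^\fc$. By Proposition \ref{prop:disc}, $\iota(A^\circ)$ is therefore contained in $K\{Z\}^\circ$. But $y_{1,0}\in A^\circ$, and since $D_{1,0}=-1$,
\[
\iota(y_{1,0})=\rho\,(Z^{-1})^\sharp\notin K\{Z\}^\circ.
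\]
This is a contradiction, so $A$ is not perfectoid.

The functions $a,b\in\Gamma$ have no common zero on $X^\flat$. If $X^\flat$ were affinoid, they would generate the unit ideal of $\cO(X^\flat)=\Gamma[1/t]$, because every maximal ideal of a Banach algebra is the support of a continuous valuation \cite[Theorem 1.2.1]{Ber}. But $\iota^\flat$ maps this ring to $K\{Z\}^\flat$, sending $a$ to $Z$ and $b$ to $0$, and $Z$ is not a unit there.
\end{proof}

\begin{remark}
Let $S=A^\circ/p$. The proof of Proposition \ref{prop:locally-perfectoid} shows that $S[1/f]=P_a^\circ/p$ and $S[1/g]=P_b^\circ/p$, so both rings have surjective Frobenius. By Theorems \ref{thm:epic} and \ref{thm:example}, the Frobenius of $S$ is not even epic, and $\Omega_{S/\mathbf{F}_p}$ is a non-zero module supported on $V(f,g)$. By \eqref{eq:unit}, no rank one point of $X$ specializes into this closed subset of $\operatorname{Spec}S$.
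\end{remark}

\begin{remark}
Our example is infinite dimensional, and we do not know whether there is a finite dimensional one. We have also not decided whether Theorem \ref{thm:gap}(b) holds for an element of valuation exactly $p/(p-1)$, or for coverings with more than two members.
\end{remark}

\end{document}
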